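\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm,esint}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Hm}{{\mathcal H}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\BV}{\mathrm{BV}}
\newcommand{\res}{\mathbin{\llcorner}}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\osc}{osc}

\begin{document}
\title{Partial regularity of $1$-harmonic maps
\thanks{{\bf Mathematics Subject Classification}: Primary 58E20; Secondary 49N60, 26B30.
\hfill\break {\it Keywords\,}: $1$-harmonic map, total variation, stationary map, BV, jump set, singular set.}}
\author{Claude}
\date{Autonomous unpublished manuscript}
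\maketitle

\begin{abstract}
We show that a stationary $1$-harmonic map of class $W^{1,1}$, from a domain in $\R^n$ into an arbitrary closed Riemannian manifold, is continuous outside a closed set of zero $(n-1)$-dimensional measure. This is the theorem of Evans and Bethuel at the endpoint $p=1$. The tools are an oscillation estimate for stationary BV maps and a weak Bochner inequality. We also show that manifold-valued minimizers of the total variation are continuous wherever they are approximately continuous, and that without stationarity a $1$-harmonic BV map can be discontinuous everywhere.
\end{abstract}

\section{Introduction}

Partial regularity is a central theme in the theory of $p$-harmonic maps into a closed manifold $N$. For minimizers it was established in \cite{SU} when $p=2$, and in \cite{HL}, \cite{L} for all $p>1$. For critical points the situation is more delicate. Weakly harmonic maps can be discontinuous everywhere \cite{R}, but Evans \cite{E} and Bethuel \cite{B} proved that stationary harmonic maps are smooth outside a closed set of zero $\Hm^{n-2}$-measure; see also \cite{RS}. For $1<p<n$, $p\ne2$, the analogous result is known for spheres and homogeneous targets, see \cite{F}, \cite{TW}, \cite{NVV}.

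At the endpoint $p=1$ the energy is the total variation. Its relaxation among manifold-valued maps is studied in \cite{GMS}, \cite{GM}, \cite{ACL}, and it is used to denoise manifold-valued images \cite{WDS}. The work on its critical points and its gradient flow has dealt with symmetric solutions \cite{DGM}, special targets \cite{GMM}, Lipschitz solutions \cite{GLM} and curves \cite{GLM2}. To our knowledge, partial regularity has remained open for $p=1$, even for minimizers with values in a sphere. The methods used for $p>1$ give a decay estimate for the energy, and for $p=1$ there is no such estimate, since every monotone reparametrization of a minimizing geodesic is a minimizer. The partial regularity theory for linear growth in \cite{GK} needs a strong quasiconvexity that the total variation lacks. Our main goal is to show that the Evans--Bethuel theorem nevertheless holds for $p=1$, and for every target: a stationary $1$-harmonic map in $W^{1,1}$ is continuous outside a closed $\Hm^{n-1}$-null set (Theorem~\ref{thm:main}).

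We work on an open subset of $\R^n$ and make no assumption on the curvature or the topology of $N$. Since minimizers in general exist only in BV, we allow jumps whenever possible, and charge each jump the geodesic distance between its two values. In this class we prove that a stationary map is continuous at $\Hm^{n-1}$-almost every point outside its jump set (Theorem~\ref{thm:osc}). A minimizer is continuous at every point of approximate continuity, and outside a set of dimension at most $n-2$ each of its discontinuities has a planar jump as a blow-up (Theorem~\ref{thm:min}). Stationarity cannot be dropped in BV (Theorem~\ref{thm:example}).

The closest earlier results concern real-valued functions. Their level sets are area minimizing \cite{BDGG}, and this is combined with density estimates in \cite[Theorem 4.1]{HKLS} to obtain continuity outside the jump set, and with the strict maximum principle of \cite{Si2} in \cite{SWZ} to solve the Dirichlet problem with continuous data. For maps neither step is available. We replace the first by a De Giorgi iteration with convex functions on the target, used as in \cite{HKW}, and absorb the errors by the trace inequality of \cite{MZ}. We replace the second by a weak form of the subharmonicity of $\log|Du|$, which for minimal graphs goes back to \cite{BDGM}. The chain rule that this requires is proved by a commutator argument in the manner of \cite{DL}.

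Section~2 fixes the definitions, and Section~3 contains the oscillation estimate. We prove the Bochner inequality in Section~4 and the main theorem in Section~5. Section~6 treats minimizers, and Section~7 gives the nowhere continuous example.

\section{Notation and background}

Throughout, $n\ge2$, the set $\Omega\subset\R^n$ is open, and $N\subset\R^m$ is a smooth, compact, connected submanifold without boundary, with geodesic distance $d$. The letter $C$ stands for constants depending only on $n$ and $N$; any other dependence is shown by a subscript. We write $B_r=B(0,r)$, and matrices carry the Euclidean (Frobenius) norm.

For a Radon measure $\nu$ on $\R^n$, let $[\nu]:=\sup_{x,r}r^{1-n}\nu(B(x,r))$. The trace inequality of Meyers and Ziemer \cite{MZ} states that
\begin{equation}\label{eq:MZ}
\int|f|\,d\nu\le C[\nu]\,|Df|(\R^n)
\end{equation}
for $f\in C_c^\infty(\R^n)$. By Fatou's lemma it extends to compactly supported $f\in\BV(\R^n)$, where on the left $f$ is the pointwise limit of its mollifications.

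For the theory of BV functions we refer to \cite{AFP}. If $u\in\BV_\loc(\Omega;N)$ has jump set $J_u$, traces $u^\pm$, normal $\nu_u$ and diffuse derivative $\widetilde Du$, its energy is the measure
\[
\mu=\mu_u:=|\widetilde Du|+d(u^+,u^-)\,\Hm^{n-1}\res J_u .
\]
Note that $|Du|\le\mu\le C|Du|$. We let $z=(z_1,\dots,z_n)$ be the density of $Du$ with respect to $|Du|$, and we set $P:=I-z^Tz$. Then $0\le P\le I$ and $\tr P=n-1$ $\mu$-a.e. The derivative of the energy along the flow of a vector field $X$ on $\Omega$ is $\int\tr(P\,DX)\,d\mu$.

We choose $u(x)$ in the intersection over $r>0$ of the essential ranges of $u|_{B(x,r)}$. This changes $u$ only on a null set, and it makes the oscillation on an open set equal to the essential oscillation.

\begin{definition}
Let $\Lambda\ge0$. A map $u\in\BV_\loc(\Omega;N)$ is \emph{$\Lambda$-stationary} if the following conditions hold for all open $U\Subset\Omega$. First, if $Y(x,p)\in T_pN$ is smooth and compactly supported in $U\times N$, and $u_t:=\exp_u(tY(\cdot,u))$, then
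\begin{equation}\label{eq:outer}
\liminf_{t\to0^+}\frac{\mu_{u_t}(U)-\mu_u(U)}{t}\ge-\Lambda\int|Y(x,u)|\,dx .
\end{equation}
Second, for all $X\in C_c^1(U;\R^n)$,
\begin{equation}\label{eq:inner}
\Big|\int\tr(P\,DX)\,d\mu\Big|\le\Lambda\int|X|\,d\mu .
\end{equation}
We call $u$ \emph{$1$-harmonic} if \eqref{eq:outer} holds with $\Lambda=0$, and \emph{stationary $1$-harmonic} if it is $0$-stationary.
\end{definition}

\begin{definition}
A map $u\in\BV_\loc(\Omega;N)$ is a \emph{$\Lambda$-minimizer} if
\[
\mu_u(U)\le\mu_w(U)+\Lambda\int_U|u-w|\,dx
\]
whenever $U\Subset\Omega$ and $w\in\BV_\loc(\Omega;N)$ agrees with $u$ outside a compact subset of $U$.
\end{definition}

Every $\Lambda$-minimizer is $\Lambda$-stationary. For any measurable $f:\Omega\to N$, the minimizers of the Rudin--Osher--Fatemi energy $\mu_u(\Omega)+\lambda\int d(u,f)^2\,dx$ are $\Lambda$-minimizers with $\Lambda=C\lambda$.

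The usual test with radial vector fields, as in \cite[\S17]{Si}, shows that under \eqref{eq:inner} the quantity $e^{\Lambda r}r^{1-n}\mu(B(x,r))$ is nondecreasing in $r$. When $\Lambda=0$ it gives the identity
\begin{equation}\label{eq:mono}
\frac{\mu(B(x,r))}{r^{n-1}}-\frac{\mu(B(x,t))}{t^{n-1}}=\int_{B(x,r)\setminus B(x,t)}\frac{(I-P)(y-x)\cdot(y-x)}{|y-x|^{n+1}}\,d\mu(y).
\end{equation}
Only \eqref{eq:inner} and the conditions $0\le P\le I$, $\tr P=n-1$ are used here. It follows that
\begin{equation}\label{eq:morrey}
[\mu\res B(x,r)]\le Cr^{1-n}\mu(B(x,2r))\quad\text{if }B(x,2r)\Subset\Omega\text{ and }\Lambda r\le2 .
\end{equation}
It also follows that the density $\Theta(x):=\lim_{r\to0}\mu(B(x,r))/(\alpha r^{n-1})$ exists and is upper semicontinuous; here $\alpha$ is the volume of the unit ball of $\R^{n-1}$. By \cite[Proposition 3.92]{AFP},
\begin{equation}\label{eq:null}
\Hm^{n-1}(\{\Theta>0\}\setminus J_u)=0 .
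\end{equation}

Finally, let $u\in W^{1,1}_\loc(\Omega;N)$ and $W:=|Du|$, so that $d\mu=W\,dx$. With $V=Y(\cdot,u)$, condition \eqref{eq:outer} for $\Lambda=0$ reads
\[
\int_{\{W>0\}}\langle z,DV\rangle\,dx+\int_{\{W=0\}}|DV|\,dx\ge0 .
\]
By the Hahn--Banach theorem, this holds if and only if $z$ extends to $\{W=0\}$ so that
\begin{equation}\label{eq:EL}
z_i\in T_uN,\qquad |z|\le1,\qquad Du=Wz,\qquad \int\langle z,DV\rangle\,dx=0 .
\end{equation}
This is the usual weak form of $\operatorname{div}(Du/|Du|)\perp T_uN$. By mollifying and projecting, \eqref{eq:EL} holds for every compactly supported $V\in W^{1,1}\cap L^\infty$ with $V\in T_uN$ a.e. Since $z$ is tangent, $DV$ may be replaced by the covariant derivative.

\section{Continuity of stationary maps outside their jump sets}

The following estimate is the basis for the rest of the paper.

\begin{theorem}\label{thm:osc}
Let $u\in\BV_\loc(\Omega;N)$ be $\Lambda$-stationary. If $B(x,4r)\Subset\Omega$ and $\Lambda r\le1$, then
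\[
\osc_{B(x,r)}u\le Cr^{1-n}\mu(B(x,4r)).
\]
In particular, $u$ is continuous at each point where $\Theta=0$, and so at $\Hm^{n-1}$-a.e.\ point of $\Omega\setminus J_u$.
\end{theorem}

The proof rests on a Caccioppoli inequality for the distance to a point. Fix $R>0$ so small that $3R$ is less than the injectivity radius and, for each $p\in N$, the Hessian of $d_p:=d(\cdot,p)$ is at least $1/(2d_p)$ in the directions orthogonal to $\nabla d_p$ on $\{0<d_p\le R\}$. Put $F_k(t):=(t-k)_+^2/t$.

\begin{lemma}\label{lem:cacc}
There is $\eps_1=\eps_1(n,N)>0$ with the following property. Let $u$ be $\Lambda$-stationary, and let $B\Subset\Omega$ be a ball with $[\mu\res B]\le\eps_1$. If $p\in N$, $f:=d(u,p)$, $0<k\le R/4$ and $0\le\phi\in C_c^\infty(B)$, then
\[
|D(\phi F_k(f))|(B)\le C\int(|\nabla\phi|+\Lambda\phi)(f-k)_+\,dx .
\]
\end{lemma}

\begin{proof}
At $\Hm^{n-1}$-a.e.\ $x\in J_u\cap B$ we have $d(u^+,u^-)=\Theta(x)\le C\eps_1<R/2$, so the two traces are joined by a unique minimizing geodesic $\gamma_x$. Define a measure $\hat\mu$ on $B\times N$ by
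\[
\int\psi\,d\hat\mu:=\int_B\psi(x,\tilde u(x))\,d|\widetilde Du|+\int_{J_u\cap B}\int_{\gamma_x}\psi(x,\cdot)\,ds\,d\Hm^{n-1},
\]
where $\tilde u$ is the approximate limit of $u$. The projection of $\hat\mu$ to $B$ is $\mu$.

Let $\ell$ be smooth and convex with $0\le\ell(t)\le(t-k)_+$, so that $\ell(t)/t\le\ell'(t)\le1$. Let $0\le\kappa\le1$ be a fixed smooth function equal to $1$ on $[0,R]$ and to $0$ on $[2R,\infty)$. The vector field $Y_0:=-(\ell\kappa)(d_p)\nabla d_p$ on $N$ satisfies
\[
-\langle\nabla_\xi Y_0,\xi\rangle\ge\Big(\frac{\ell(d_p)}{2d_p}-C\chi_{\{d_p>R\}}\Big)|\xi|^2 .
\]
We use $Y=\phi Y_0$ in \eqref{eq:outer}. The diffuse part of $\mu_{u_t}$ is computed by the chain rule, and $d(u_t^+,u_t^-)$ is at most the length of the deformed curve $\gamma_x$. Letting $\ell$ tend to $(t-k)_+$, we obtain
\[
\int\phi\,\frac{(d_p-k)_+}{2d_p}\,d\hat\mu\le\int(|\nabla\phi|+\Lambda\phi)(f-k)_+\,dx+C\int_{\{d_p>R\}}\phi\,d\hat\mu .
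\]
Since $0\le F_k'(t)\le2(t-k)_+/t$, the left side is at least $C^{-1}\int\phi\,d|DF_k(f)|$.

Let $G$ be the set of points of $B$ at which the approximate limit of $u$, or both of its traces, lie in $\{d_p>R/2\}$. As the geodesics $\gamma_x$ are shorter than $R/2$, the last integral is at most $\int_G\phi\,d\mu$. On $G$ the mollifications of $\phi F_k(f)$ have limit at least $R\phi/8$. Hence \eqref{eq:MZ} gives
\[
\int_G\phi\,d\mu\le C\eps_1|D(\phi F_k(f))|(B).
\]
Because $F_k(f)\le(f-k)_+$, the claim follows by absorbing this term.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:osc}]
Let $\eps:=r^{1-n}\mu(B(x,4r))$. Since $N$ is bounded, we may assume that $\eps$ is positive and smaller than a constant depending on $n$ and $N$. By \eqref{eq:morrey}, Lemma~\ref{lem:cacc} applies in $B(x,2r)$. By the Poincar\'e inequality, there is $p\in N$ such that $f=d(u,p)$ has mean value at most $C\eps$ on $B(x,2r)$.

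For $0<k\le R/8$ and $j\ge0$, set $k_j:=(2-2^{-j})k$, $B^j:=B(x,(1+2^{-j})r)$ and
\[
U_j:=k^{-1}r^{-n}\int_{B^j}(f-k_j)_+\,dx .
\]
We have $(f-k_{j+1})_+\le2^{j+2}F_{k_j}(f)$ and $|B^j\cap\{f>k_{j+1}\}|\le2^{j+1}r^nU_j$. Apply the lemma with a cutoff function between $B^{j+1}$ and $B^j$. The Sobolev and H\"older inequalities then give $U_{j+1}\le C8^jU_j^{1+1/n}$. Hence $U_j\to0$ if $U_0$ is below a constant depending on $n$ and $N$, which is the case when $k$ is a large fixed multiple of $\eps$. Thus $f\le2k\le C\eps$ in $B(x,r)$. The last assertion follows from \eqref{eq:null}.
\end{proof}

\section{A Bochner inequality}

Theorem~\ref{thm:osc} leaves open the possibility of a dense set of small discontinuities. To exclude them for Sobolev maps we need second order information. In this section $u\in W^{1,1}_\loc(\Omega;N)$ is stationary $1$-harmonic, $B_{16}\Subset\Omega$, and $\mu(B_{16})\le\eps$, where $\eps>0$ is small depending on $n$ and $N$. By \eqref{eq:morrey} and Theorem~\ref{thm:osc},
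\[
[\mu\res B_4]+\osc_{B_4}u\le C\eps .
\]
We fix $z$ as in \eqref{eq:EL}. For $\xi\in\R^n$ we write
\[
\xi\times z:=(\xi_iz_k-\xi_kz_i)_{i<k},\qquad\nabla^z\phi:=\nabla\phi\times z .
\]
Then $|\xi\times z|^2=|\xi|^2|z|^2-|z\xi|^2$, and so $\langle\nabla^z\phi,\nabla^z\psi\rangle=P\nabla\phi\cdot\nabla\psi$ $\mu$-a.e. The field $\beta$ in the next result plays the role of $\nabla^z\log W$.

\begin{proposition}\label{prop:bochner}
There is a field $\beta\in L^2(B_1,\mu)$ with the following two properties.

{\rm(i)} For every $\phi\in\Lip_c(B_1)$,
\begin{equation}\label{eq:bochner}
\frac1{16}\int\phi^2|\beta|^2\,d\mu+2\int\phi\langle\beta,\nabla^z\phi\rangle\,d\mu\le C\eps^2\int|\nabla^z\phi|^2\,d\mu .
\end{equation}

{\rm(ii)} If $k\in C^1((0,\infty))$ and both $k(t)$ and $tk'(t)$ are bounded, then there are uniformly bounded $C^1$ functions $k_j$ such that $k_j\to k(W)$ $\mu$-a.e.\ in $B_1$ and $\nabla^zk_j\to Wk'(W)\beta$ in $L^2(B_1,\mu)$.
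\end{proposition}

We prepare for the proof with three lemmas on difference quotients. For $x,y\in B_4$, let $v(x,y):=\exp_{u(x)}^{-1}u(y)$, and let $\tau_{xy}:T_{u(y)}N\to T_{u(x)}N$ be parallel transport along the minimizing geodesic. With $v\wedge z:=(v\wedge z_i)_i$, define
\[
a(x,y):=|\tau_{xy}z(y)-z(x)|,\qquad b(x,y):=|v(x,y)\wedge z(x)|,\qquad\delta:=\sqrt{a^2+b^2}.
\]
The function $a$ is symmetric, and $|b(x,y)-b(y,x)|\le C\eps\,a(x,y)$.

By the Jacobi equation, the covariant derivative of $v=\exp_p^{-1}q$ in the direction $(\xi,\xi')\in T_pN\times T_qN$ is
\begin{equation}\label{eq:jacobi}
-(I+R_1)\xi+(I+R_2)\tau\xi',\quad\text{where }|\langle R_j\xi,\eta\rangle|\le C|v\wedge\xi|\,|v\wedge\eta| .
\end{equation}
Indeed, $R_1$ and $R_2$ are of order $|v|^2$, annihilate $v$, and take values in $v^\perp$. In particular,
\begin{equation}\label{eq:zhat}
D_yv(x,y)=W(y)\hat z(x,y),\quad\text{where }|\hat z(x,y)-\tau_{xy}z(y)|\le C|v(x,y)|\,\delta(x,y).
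\end{equation}

\begin{lemma}\label{lem:three}
For $o,x,y\in B_4$ we have $\delta(x,y)\le C(\delta(o,x)+\delta(o,y))$ and
\[
b(x,y)\le|(v(o,y)-v(o,x))\wedge z(o)|+C\eps(\delta(o,x)+\delta(o,y)).
\]
\end{lemma}

\begin{proof}
Let $v_1=v(o,x)$ and $v_2=v(o,y)$. The expressions
\[
\tau_{ox}\tau_{xy}\tau_{yo}-I\qquad\text{and}\qquad\tau_{ox}v(x,y)-(v_2-v_1)
\]
are smooth functions of $(u(o),v_1,v_2)$ which vanish when $v_1$ and $v_2$ are linearly dependent. Their derivatives in $v_2$ vanish for $v_1=0$, so both are bounded by $C|v_1\wedge v_2|$. The triangle inequality for the sine of the angle between lines gives
\[
|v_1\wedge v_2|\,|z(o)|\le|v_1|\,b(o,y)+|v_2|\,b(o,x)\le C\eps(\delta(o,x)+\delta(o,y)).
\]
It remains to note that
\begin{align*}
a(x,y)&\le a(o,x)+a(o,y)+C|v_1\wedge v_2|\,|z(o)|,\\
b(x,y)&\le|(v_2-v_1)\wedge z(o)|+C|v_1\wedge v_2|\,|z(o)|+|v(x,y)|\,a(o,x).\qedhere
\end{align*}
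\end{proof}

Now fix $\phi\in\Lip_c(B_4)$, and for small $h>0$ put
\[
E(h):=\int\phi(x)^2\fint_{B(x,h)}\delta(x,y)^2\,dy\,d\mu(x).
\]
Let $K(h)$ be the same integral with $b$ in place of $\delta$. We also set
\[
M(x):=\fint_{B(x,8h)}W\,dy,\qquad e(x):=\fint_{B(x,8h)}\fint_{B(x,8h)}\delta(y,w)^2W(y)\,dy\,dw .
\]
If $|x-x'|\le Ch$, then $\phi(x)^2\le2\phi(x')^2+C_\phi h^2$. Moreover $\fint_{B(x,h)}\delta(x,y)^2dy\to0$ in $L^1_{\loc}(B_4,\mu)$ as $h\to0$. So in integrals like those above we may move the argument of $\phi$ by $Ch$, at the cost of a factor $2$ and an error $o(h^2)$. Together with Lemma~\ref{lem:three}, this gives
\begin{equation}\label{eq:eE}
\int\phi^2e\,dx+\int\phi(x)^2M(x)\fint_{B(x,h)}\delta(x,y)^2\,dy\,dx\le CE(16h)+o(h^2).
\end{equation}
Lemma~\ref{lem:three} also shows that the mean value of $\delta^2$ over $B(x,8h)\times B(x,8h)$, multiplied by $M(x)$, is at most $Ce(x)$.

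The curvature of $N$ enters our estimates through $K(h)$, which the next lemma controls.

\begin{lemma}\label{lem:hardy}
As $h\to0$,
\[
K(h)\le C\eps^2\Big(E(16h)+h^2\int|\nabla^z\phi|^2\,d\mu\Big)+o(h^2).
\]
\end{lemma}

\begin{proof}
Let $s:=(\sum_{i,k}|z_i\wedge z_k|^2)^{1/2}$, so that $|s(x)-s(y)|\le Ca(x,y)$. If $\sigma$ is the largest singular value of $z$, then $s^2=|z|^4-|z^Tz|^2\le2(|z|^2-\sigma^2)$. Therefore
\begin{equation}\label{eq:s}
s\,|\xi|\le\sqrt2\,|\xi\times z|\qquad\text{for all }\xi\in\R^n .
\end{equation}
Take a standard mollifier $\rho\in C_c^\infty(B_8)$ which is positive on $\overline B_4$, and put $\overline W:=W*\rho_h$, $\bar s:=s*\rho_h$ and $f:=\bar s\,\overline W$.

\emph{Step 1.} Fix $x$ in the support of $\phi$, and let $B=B(x,2h)$. By \eqref{eq:morrey},
\[
\theta:=[\mu\res B]\le Ch\overline W(x)\le C\eps .
\]
We claim that if $F\in W^{1,1}(B)\cap L^\infty(B)$ satisfies $|DF|\le GW$, then
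\begin{equation}\label{eq:wP}
\int_B\fint_B|F(y)-F(w)|^2\,dw\,d\mu(y)\le C\theta^2\int_BG^2\,d\mu .
\end{equation}
We may assume that $F$ is scalar with median zero. Let $\nu$ be the sum of $\mu\res B$ and the uniform measure on $B$ with the same mass, so that $[\nu]\le C\theta$. The function $F|F|$ also has median zero. By the Poincar\'e inequality, extension from $B$, and \eqref{eq:MZ}, we get $\int F^2d\nu\le C\theta\int_B|F|G\,d\mu$. The Cauchy--Schwarz inequality now gives \eqref{eq:wP}.

For $o\in B$ we take $F=v(o,\cdot)\wedge z(o)$. By \eqref{eq:zhat} we may use $G=s(o)+C\delta(o,\cdot)$. We insert \eqref{eq:wP} in the second inequality of Lemma~\ref{lem:three} and average over $o$. Since $M\fint_Bs^2\le2M\bar s^2+Ce$ at $x$, the result is
\[
\fint_B\fint_Bb(y,w)^2W(y)\,dy\,dw\le C\eps^2e(x)+Ch^2f(x)^2M(x).
\]
Integration against $\phi^2$ yields
\begin{equation}\label{eq:K}
K(h)\le C\eps^2\int\phi^2e\,dx+Ch^2\int\phi^2f^2M\,dx+o(h^2).
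\end{equation}

\emph{Step 2.} We show that
\begin{equation}\label{eq:gradf}
|\nabla f|\le Ch^{-1}\sqrt{Me}.
\end{equation}
The term $\overline W|\nabla\bar s|$ has this bound because $|s(o)-s(w)|\le C\delta(o,w)$. For the other term, let $o\in B(x,8h)$. As $D_yv(o,y)$ is curl free, $\int\nabla\rho_h(x-y)\times\hat z(o,y)W(y)\,dy=0$. Thus by \eqref{eq:s} and \eqref{eq:zhat},
\begin{align*}
s(o)|\nabla\overline W(x)|&\le\sqrt2\,\Big|\int\nabla\rho_h(x-y)\times(z(o)-\hat z(o,y))W(y)\,dy\Big|\\
&\le\frac Ch\fint_{B(x,8h)}\delta(o,y)W(y)\,dy .
\end{align*}
Averaging over $o$ with the weight $\rho_h(x-o)$ proves \eqref{eq:gradf}.

\emph{Step 3.} On the support of $\phi$, the measure $M\,dx$ is an average of translates of $\mu\res B_4$. Hence \eqref{eq:MZ} gives
\[
\int\phi^2f^2M\,dx\le C\eps\int\big(\phi^2f|\nabla f|+|\phi|\,|\nabla\phi|f^2\big)\,dx .
\]
Using \eqref{eq:gradf}, the bound $f\le C\bar sM$ and the Cauchy--Schwarz inequality, we find
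\[
\int\phi^2f^2M\,dx\le C\eps^2\Big(h^{-2}\int\phi^2e\,dx+\int|\nabla\phi|^2\bar s^2M\,dx\Big).
\]
The last integral tends to $\int|\nabla\phi|^2s^2d\mu$, which is at most $2\int|\nabla^z\phi|^2d\mu$ by \eqref{eq:s}. We conclude by \eqref{eq:K} and \eqref{eq:eE}.
\end{proof}

We now use the equation. Define
\[
\Gamma(h):=\int\phi(x)\sum_i\partial_i\phi(x)\fint_{B(x,h)}\langle v(x,y),\tau_{xy}z_i(y)-z_i(x)\rangle\,dy\,dx .
\]

\begin{lemma}\label{lem:diff}
As $h\to0$, we have $E(h)=O(h^2)$ and
\begin{equation}\label{eq:diff}
\tfrac14E(h)+2\Gamma(h)\le C\eps^2\Big(E(16h)+h^2\int|\nabla^z\phi|^2\,d\mu\Big)+o(h^2).
\end{equation}
\end{lemma}

\begin{proof}
Fix $y\in B_h$. Write $x'=x+y$, $W'=W(x')$, $z'=z(x')$, $b=b(x,x')$ and $b'=b(x',x)$. We test \eqref{eq:EL} with $\phi^2v(x,x')$, test the equation for $u(\cdot+y)$ with $\phi^2v(x',x)$, and add the results. By \eqref{eq:jacobi} and the identity $\tau_{xx'}v(x',x)=-v(x,x')$,
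\begin{multline*}
\int\phi^2(W+W')(1-\langle z,\tau z'\rangle)\,dx+2\int\phi\sum_i\partial_i\phi\,\langle v,\tau z_i'-z_i\rangle\,dx\\
\le C\int\phi^2(W+W')(b^2+b'^2)\,dx .
\end{multline*}
Here $1-\langle z,\tau z'\rangle\ge a^2/2$, and
\[
(W+W')(b^2+b'^2)\le C(Wb^2+W'b'^2)+C\eps^2(W+W')a^2 .
\]
We absorb the last term, average over $y$, and change variables in the term $W'b'^2$. This gives $\frac14E(h)+2\Gamma(h)\le CK(h)+o(h^2)$, and \eqref{eq:diff} follows from Lemma~\ref{lem:hardy}.

By Theorem~\ref{thm:osc},
\begin{equation}\label{eq:vM}
|v(x,y)|\le ChM(x)\qquad\text{for }y\in B(x,h).
\end{equation}
Hence \eqref{eq:eE} implies $|\Gamma(h)|\le C_\phi h(E(16h)+h^2)^{1/2}$ for small $h$. If $\eps$ is small, then \eqref{eq:diff} and Young's inequality give
\[
\frac{E(h)}{h^2}\le\frac12\,\frac{E(16h)}{(16h)^2}+C_\phi
\]
for all sufficiently small $h$. Since $E$ is bounded, iteration shows that $E(h)=O(h^2)$.
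\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:bochner}]
\emph{Step 1: the definition of $\beta$.} By Lemma~\ref{lem:diff}, the difference quotients
\[
\zeta_h(x,y):=h^{-1}\big(\tau_{x,x+hy}z(x+hy)-z(x)\big)
\]
are bounded in $L^2_\loc(B_4\times\R^n,\mu\otimes dy)$ as $h\to0$. From now on, $h\to0$ along a fixed sequence for which they converge weakly to some $\zeta$. As $u\in W^{1,1}_\loc$, we also have
\begin{equation}\label{eq:vconv}
h^{-1}v(x,x+hy)\to W(x)\sum_ky_kz_k(x)\qquad\text{in }L^1_\loc(dx\,dy).
\end{equation}

We check that $\zeta$ is linear in $y$. By the holonomy bound in the proof of Lemma~\ref{lem:three},
\[
|\zeta_h(x,y+y')-\zeta_h(x,y)-\tau_{x,x+hy}\zeta_h(x+hy,y')|\le\frac Ch|v(x,x+hy)|\,|v(x,x+hy+hy')|,
\]
and the right side tends to zero in $L^1_\loc$ by \eqref{eq:vconv}. Let $S=\{W>\sigma\}$ with $\sigma>0$, so that $\chi_S(x)\zeta_h$ is bounded in $L^2_\loc(dx\,dy)$. Multiply the inequality by $\chi_S(x)\chi_S(x+hy)$. In measure, $\chi_S(x+hy)\to\chi_S(x)$ and $\tau_{x,x+hy}$ tends to the identity, while translation by $hy$ does not affect weak limits. Therefore $\zeta(x,y+y')=\zeta(x,y)+\zeta(x,y')$ for a.e.\ $x\in S$ and a.e.\ $y,y'$. Consequently
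\[
\zeta(x,y)=\sum_ky_kZ_k(x),\qquad Z_k=(Z_{k1},\dots,Z_{kn}).
\]
For $\mu$-a.e.\ $x$ we have $|z(x)|=1$, and so $\langle z,\zeta_h\rangle\le0$. A nonpositive linear function vanishes, whence $\sum_i\langle z_i,Z_{ki}\rangle=0$ for each $k$. Set $\beta_{ik}:=Z_{ki}-Z_{ik}$ and $\beta:=(\beta_{ik})_{i<k}$. Then
\begin{equation}\label{eq:beta}
|\beta|^2\le2|Z|^2,\qquad\langle\beta,\xi\times z\rangle=\sum_{i,k}\xi_i\langle z_k,Z_{ki}\rangle .
\end{equation}

\emph{Step 2: proof of {\rm(i)}.} In $h^{-2}\Gamma(h)$ we may replace $h^{-1}v$ by its limit \eqref{eq:vconv}, with an error that tends to zero. Indeed, the difference $g_h$ between the two tends to zero in $L^1_{\loc}$, and $|g_h|\le C(M+W)$ for $|y|<1$ by \eqref{eq:vM}. So $\iint\phi^2|g_h||\zeta_h|^2$ is bounded by \eqref{eq:eE}, and the Cauchy--Schwarz inequality applies.

For each fixed $t>0$ the same argument works at the scale $th$, and $\zeta_{th}(x,y)=t^{-1}\zeta_h(x,ty)$ has the same weak limit $\zeta$. Since $\fint_{B_1}y_ky_l\,dy=\delta_{kl}/(n+2)$, we get from \eqref{eq:beta} that
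\[
\lim_{h\to0}\frac{\Gamma(th)}{(th)^2}=\frac1{n+2}\int\phi\langle\beta,\nabla^z\phi\rangle\,d\mu .
\]
Let $\overline E:=\sup_{t>0}\limsup_{h\to0}(th)^{-2}E(th)$, which is finite by Lemma~\ref{lem:diff}. Using \eqref{eq:diff} at the scales $th$ and taking the supremum over $t$, we obtain
\[
\frac14\overline E+\frac2{n+2}\int\phi\langle\beta,\nabla^z\phi\rangle\,d\mu\le C\eps^2\Big(\overline E+\int|\nabla^z\phi|^2\,d\mu\Big).
\]
For small $\eps$ we absorb $C\eps^2\overline E$, keeping $\overline E/8$ on the left. By weak lower semicontinuity, $(n+2)\overline E\ge\int\phi^2|Z|^2d\mu\ge\frac12\int\phi^2|\beta|^2d\mu$. This proves \eqref{eq:bochner}.

\emph{Step 3: proof of {\rm(ii)}.} Now let $\rho(y)=ce^{-|y|}$ have integral one, and let $\chi\in C_c^\infty(B_3)$ satisfy $0\le\chi\le1$ and $\chi=1$ on $B_2$. Define the $C^1$ functions $W_h:=h+\rho_h*(\chi W)$. It suffices to show that
\begin{equation}\label{eq:logW}
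\nabla^z\log W_h\rightharpoonup\beta\qquad\text{in }L^2(B_1,\mu).
\end{equation}
Indeed, $W_h\to W$ at Lebesgue points, so \eqref{eq:logW} gives $\nabla^zk(W_h)\rightharpoonup Wk'(W)\beta$. Mazur's lemma then provides the functions $k_j$ as convex combinations of the $k(W_h)$.

Let $x\in B_1$. We have $\int\nabla_y[\rho_h(x-y)\chi(y)]\times D_yv(x,y)\,dy=0$, and the term containing $\nabla\chi$ is $O(h^{-n}e^{-1/h})$. Hence, uniformly in $x$,
\begin{equation}\label{eq:comm}
\nabla^z\log W_h(x)=\int\nabla\rho(y)\times\hat\zeta_h(x,y)\,w_h(x,y)\,dy+o(1),
\end{equation}
where
\[
\hat\zeta_h:=\frac{\hat z(x,x+hy)-z(x)}h,\qquad w_h:=\frac{(\chi W)(x+hy)}{W_h(x)},
\]
and $\hat\zeta_h:=0$ if $x+hy\notin B_3$. Note that $|\nabla\rho|\le\rho$ and $\int\rho w_h\,dy\le1$. We claim that for small $h$,
\begin{equation}\label{eq:twoweight}
\int_{B_1}\int|\hat\zeta_h|^2(1+w_h)\rho\,dy\,d\mu\le C_u .
\end{equation}

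By Lemma~\ref{lem:diff}, $\int_{B_3}t^{-n}\int_{B_3\cap B(x,t)}\delta(x,y)^2dy\,d\mu(x)\le C_ut^2$ for small $t$, and hence trivially for all $t>0$. Summing over $t=jh$, $j\ge1$, gives
\begin{equation}\label{eq:exp}
\int_{B_3}\int_{B_3}\rho_h(x-y)\delta(x,y)^2\,dy\,d\mu(x)\le C_uh^2 .
\end{equation}
Since $|\hat\zeta_h|\le Ch^{-1}\delta(x,x+hy)$, this bounds the part of \eqref{eq:twoweight} without $w_h$. For the other part, put $x'=x+hy$. By Lemma~\ref{lem:three},
\[
\delta(x,x')^2\le C\fint_{B(x,h)}\big(\delta(x,o)^2+\delta(x',o)^2\big)\,do .
\]
The first term is handled by $\int\rho w_h\,dy\le1$ and Lemma~\ref{lem:diff}. In the second we integrate first with respect to $x\in B(o,h)$. For such $x$ we have $\rho_h(x-x')\le C\rho_h(o-x')$ and $\fint_{B(o,h)}W\le CW_h(x)$. Therefore this term contributes at most
\[
Ch^{-2}\int_{B_3}\int_{B_2}\rho_h(o-x')\delta(x',o)^2\,do\,d\mu(x'),
\]
which is bounded by \eqref{eq:exp}. This proves \eqref{eq:twoweight}.

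By \eqref{eq:twoweight} and the Cauchy--Schwarz inequality, \eqref{eq:comm} is bounded in $L^2(B_1,\mu)$. At Lebesgue points where $W>0$, the integral $\int|w_h-1|\rho\,dy$ tends to zero, and it never exceeds $2$. Using \eqref{eq:twoweight} again, we may replace $w_h$ by $1$ in \eqref{eq:comm} with an error that tends to zero in $L^1(B_1,\mu)$. By \eqref{eq:zhat}, $\hat\zeta_h$ has the same weak limit as $\zeta_h$. The weak limit of \eqref{eq:comm} is therefore $\int\nabla\rho(y)\times\sum_ly_lZ_l\,dy$. Its $(i,k)$ component is $-Z_{ik}+Z_{ki}=\beta_{ik}$, and \eqref{eq:logW} follows.
\end{proof}

\section{Partial regularity of stationary maps}

We can now prove the main result. The modulus of continuity in it depends on the equi-integrability of $Du$; we will see in Section~6 that it cannot depend on the energy alone.

\begin{theorem}\label{thm:main}
Let $u\in W^{1,1}_\loc(\Omega;N)$ be stationary $1$-harmonic.

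{\rm(i)} There is $\eps_0=\eps_0(n,N)>0$ such that if $B_{16}\Subset\Omega$ and $\int_{B_{16}}|Du|\,dx\le\eps_0$, then for $0<r<1/32$,
\[
\osc_{B_r}u\le Cr^{1/128}+C\int_{B_1}\min\{1,r^{1/4}|Du|\}\,|Du|\,dx .
\]

{\rm(ii)} There is a relatively closed set $\Sigma\subset\Omega$ with $\Hm^{n-1}(\Sigma)=0$ such that $u$ is continuous in $\Omega\setminus\Sigma$. If $u\in W^{1,q}_\loc$ for some $q>1$, then $u$ is locally H\"older continuous in $\Omega\setminus\Sigma$.
\end{theorem}

\begin{proof}
We apply Section~4 with $\eps=\eps_0$. The plan is to prove a monotonicity formula for the part of the energy carried by large gradients. Let $\vartheta:=1/32$, and for $T>0$ define $g_T$ and $k_T\ge0$ by
\[
g_T:=\Big(1+\frac WT\Big)^{-\vartheta},\qquad k_T^2:=T\,\partial_Tg_T=-W\partial_Wg_T=\vartheta\,\frac WT\Big(1+\frac WT\Big)^{-1-\vartheta}.
\]
Both $1-g_T$ and $k_T^2$ are at most $\min\{1,W/T\}$, and
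\[
-\vartheta k_T\le2W\partial_Wk_T\le k_T .
\]
Let $\eta\in C_c^1(B_1)$ with $\eta^2\in C^2$. By Proposition~\ref{prop:bochner}(ii), we may take $\phi=\eta k_T$ in \eqref{eq:bochner}, with $\nabla^z\phi=k_T\nabla^z\eta+\eta W\partial_Wk_T\,\beta$. We get
\[
\Big(\frac1{16}-\vartheta-C\eps_0^2\Big)\int\eta^2k_T^2|\beta|^2\,d\mu+\int k_T^2\langle\beta,\nabla^z\eta^2\rangle\,d\mu\le C\eps_0^2\int k_T^2|\nabla\eta|^2\,d\mu ,
\]
and the first term is nonnegative if $\eps_0$ is small. By the same approximation we may take $X=g_T\nabla\eta^2$ in \eqref{eq:inner}, with $\nabla^zg_T=-k_T^2\beta$. It follows that
\begin{equation}\label{eq:super}
\int g_T\tr(P\,D^2\eta^2)\,d\mu=\int k_T^2\langle\beta,\nabla^z\eta^2\rangle\,d\mu\le C\eps_0^2\int k_T^2|\nabla\eta|^2\,d\mu .
\end{equation}

For $0<r\le1/2$ let $\varphi_r(x):=(1-|x|^2/r^2)_+^3$, and set
\[
I(r,T):=r^{1-n}\int(1-g_T)\varphi_r\,d\mu,\qquad L(r,T):=r^{1-n}\int k_T^2\varphi_r\,d\mu=-T\partial_TI .
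\]
Choose $\eta:=r(1-|x|^2/r^2)_+^2/\sqrt8$. Then $\nabla\eta^2=-\varphi_rx$ and $|\nabla\eta|\le C\chi_{B_r}$. As $0\le P\le I$ and $\tr P=n-1$,
\[
\tr(P\,D^2\eta^2)=-(n-1)\varphi_r-Px\cdot\nabla\varphi_r\le-(n-1)\varphi_r-x\cdot\nabla\varphi_r=r^n\partial_r(r^{1-n}\varphi_r).
\]
The left side has integral zero with respect to $\mu$, by \eqref{eq:inner}. Since $1-g_T\ge0$, inequality \eqref{eq:super} gives
\[
r\,\partial_rI(r,T)\ge-C\eps_0^2L(2r,T)\qquad\text{for }r\le1/4 .
\]

To compensate for this loss we let the threshold depend on the radius, taking $T(r):=\lambda r^{-1/2}$ with $\lambda>0$. The functions $k_{T(r)}$ and $k_{T(2r)}$ are comparable, so
\[
r\frac d{dr}I(r,T(r))\ge\frac12L(r,T(r))-C\eps_0^2L(2r,T(2r)).
\]
Integrate with respect to $dr/r$ over $(t,1/4)$, where $0<t<1/4$. For small $\eps_0$ we obtain
\begin{align*}
I(t,T(t))&\le I(\tfrac14,T(\tfrac14))+\int_{1/4}^{1/2}L(r,T(r))\,\frac{dr}r\\
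&\le C\int_{B_1}\min\{1,W/\lambda\}\,W\,dx .
\end{align*}
The remaining part of the energy is small. By H\"older's inequality and the bound $\mu(B_t)\le Ct^{n-1}$,
\[
t^{1-n}\int_{B_t}g_{T(t)}\,d\mu\le t^{1-n}T(t)^\vartheta\int_{B_t}W^{1-\vartheta}\,dx\le C(\lambda t^{1/2})^\vartheta .
\]
We add the two estimates and choose $t=8r$ and $\lambda=r^{-1/4}$. This bounds $r^{1-n}\mu(B_{4r})$ by the right side of the inequality in (i), and Theorem~\ref{thm:osc} completes the proof of (i).

For (ii), let $\Sigma:=\{\Theta\ge\eps_*\}$ with $\eps_*:=16^{1-n}\eps_0/\alpha$. This set is relatively closed because $\Theta$ is upper semicontinuous. It is $\Hm^{n-1}$-null by \eqref{eq:null}, since $\Hm^{n-1}(J_u)=0$ for a Sobolev map. If $x\notin\Sigma$, then after a fixed rescaling, (i) applies at every point of a neighborhood of $x$. The integral in (i) tends to zero with $r$ by dominated convergence. For $1<q\le2$ it is at most $r^{(q-1)/4}\int_{B_1}|Du|^q\,dx$, which gives the H\"older continuity.
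\end{proof}

\section{Regularity of minimizers}

For minimizers in BV, Theorem~\ref{thm:osc} can be improved to statements that hold at every point. Part (i) below extends \cite[Theorem 4.1]{HKLS}, for Euclidean domains, from functions to maps. The whole theorem applies to the Rudin--Osher--Fatemi problem with arbitrary data.

\begin{theorem}\label{thm:min}
Let $u\in\BV_\loc(\Omega;N)$ be a $\Lambda$-minimizer.

{\rm(i)} The map $u$ is continuous at every point where it has an approximate limit.

{\rm(ii)} If $x\in J_u$ and $0<\sigma<1$, then $u(y)\to u^\pm(x)$ as $y\to x$ in the cone $\pm(y-x)\cdot\nu_u(x)\ge\sigma|y-x|$.

{\rm(iii)} Outside a set of Hausdorff dimension at most $n-2$, each point $x$ of discontinuity has the following property. There are radii $r_j\to0$, a hyperplane $H\ni0$ and points $p,q\in N$ with $d(p,q)=\Theta(x)>0$, such that $u(x+r_j\,\cdot)$ converges locally uniformly in $\R^n\setminus H$ to $p$ on one side of $H$ and to $q$ on the other.
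\end{theorem}

\begin{proof}
Let $p\in N$, $B(x,8r)\Subset\Omega$ and $\Lambda r\le1$. We compare $u$ with the map that equals $p$ in $B(x,t)$ and $u$ elsewhere. For a.e.\ $t\in(4r,8r)$ this gives
\[
\mu(B(x,t))\le\int_{\partial B(x,t)}d(u,p)\,d\Hm^{n-1}+\Lambda\int_{B(x,t)}|u-p|\,dy .
\]
Averaging over $t$ and using Theorem~\ref{thm:osc}, we obtain
\[
\sup_{B(x,r)}|u-p|\le C\fint_{B(x,8r)}|u-p|\,dy .
\]
This proves (i). Applied at $y$, with $8r=\sigma|y-x|$ and $p=u^\pm(x)$, it also proves (ii).

For (iii) we use Federer's dimension reduction. Let $S$ be the set of points of discontinuity without the stated property; by Theorem~\ref{thm:osc}, $\Theta>0$ on $S$. Suppose that $\Hm^s(S)>0$ for some $s>n-2$. At $\Hm^s$-a.e.\ point of any set, its upper $s$-density with respect to the content $\Hm^s_\infty$ is bounded below by a positive constant depending only on $s$, see \cite[\S3]{Si}. We apply this to the sets $S\cap\{\Theta\ge\theta\}$ with $\theta$ rational. We find $x\in S$, $\theta_j\uparrow\Theta(x)$ and $r_j\to0$ such that the compact sets
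\[
A_j:=\{y\in\overline B_1:\Theta(x+r_jy)\ge\theta_j\}
\]
have $\Hm^s_\infty(A_j)\ge c>0$. A subsequence converges in the Hausdorff distance to a set $A$ with $\Hm^s_\infty(A)\ge c$. Hence $A$ contains linearly independent vectors $e_1,\dots,e_{n-1}$. Let $H$ be their span, and let $e_0=0$.

Let $\mu_j$ and $P_j$ be associated with $u_j:=u(x+r_j\,\cdot)$. Along a further subsequence, $\mu_j\to\nu$ and $P_j\mu_j\to\overline P\nu$ weakly$^*$. Here $0\le\overline P\le I$ and $\tr\overline P=n-1$, and the pair $(\nu,\overline P)$ satisfies \eqref{eq:inner} with $\Lambda=0$, and hence \eqref{eq:mono}. We have $\nu(B_t)=\alpha\Theta(x)t^{n-1}$ for all $t$, and by monotonicity the density of $\nu$ at each $e_i$ is at least $\Theta(x)$. So $t^{1-n}\nu(B(e_i,t))$ is constant, and \eqref{eq:mono} gives $\overline P(y-e_i)=y-e_i$ for $\nu$-a.e.\ $y$ and $0\le i\le n-1$. Thus $\overline P$ fixes both $H$ and $y$. Since its trace is $n-1$, this forces $y\in H$.

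Therefore $\nu$ is supported in $H$. By Theorem~\ref{thm:osc}, a subsequence of $u_j$ converges locally uniformly off $H$ to a map $u_\infty$ that takes constant values $p$ and $q$ on the two sides. We have $|D(d(u_j,p))|\le\mu_j$, so lower semicontinuity gives $d(p,q)\le\Theta(x)$. Comparing $u_j$ with $u_\infty$ in a generic ball $B_t$ gives $\mu_j(B_t)\le\alpha t^{n-1}d(p,q)+o(1)$, which is the opposite inequality. This contradicts $x\in S$.
\end{proof}

Two examples show the limits of these results. First, let $\gamma$ be a minimizing geodesic parametrized by arc length from $\gamma(0)$, and let $u(x)=\gamma(f(x_1))$ with $f$ nondecreasing. Then $u$ is a $0$-minimizer, as one sees by applying the inequality $|D(d(w,\gamma(0)))|\le\mu_w$ to a competitor $w$ and slicing in the $x_1$-direction. So in BV the discontinuities may be dense, however small the energy. In $W^{1,1}$ one cannot expect H\"older continuity, nor a modulus of continuity that depends only on the energy.

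Second, let $u(x)=x'/|x'|\in S^1$, where $x'=(x_1,x_2)$. The following averaging argument is that of Coron and Gulliver \cite{CG}. Every $w\in\BV_\loc(\R^n;S^1)$ satisfies
\[
\mu_w\ge\frac12\int_0^{2\pi}|D\chi_{\{w\cdot e^{i\theta}>0\}}|\,d\theta ,
\]
as follows by smoothing the characteristic function of a half circle and using the chain rule. For $w=u$ equality holds and the sets are half-spaces, so $u$ is a $0$-minimizer. Thus the bound $n-2$ in Theorem~\ref{thm:min}(iii) is attained, and the set $\Sigma$ in Theorem~\ref{thm:main} can have dimension $n-2$. We do not claim that the blow-up in Theorem~\ref{thm:min}(iii) is unique, nor that $\dim\Sigma\le n-2$ in general.

\section{A nowhere continuous $1$-harmonic map}

We end with a counterpart, for $p=1$, of the example of Rivi\`ere \cite{R}. It shows that Theorem~\ref{thm:osc} fails without the condition \eqref{eq:inner}.

\begin{theorem}\label{thm:example}
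For all $n\ge2$ and $k\ge1$ there is a $1$-harmonic map $u\in\BV_\loc(\R^n;S^k)$ which takes each of three distinct values on a set of positive measure in every nonempty open set.
\end{theorem}

\begin{proof}
By Fubini's theorem we may take $n=2$. Let $\omega=e^{2\pi i/3}\in S^1\subset S^k$. We consider maps $u=\sum_j\omega^j\chi_{E_j}$ with $j\in\mathbb Z/3\mathbb Z$, and we let $\Gamma_j$ be the common part of the reduced boundaries of $E_j$ and $E_{j+1}$. Given $Y$, let $\psi_j$ be the component of $Y(\cdot,\omega^j)$ in the direction $i\omega^j$. Then the left side of \eqref{eq:outer} is at least
\[
Q(u):=\sum_j\int_{E_j}|\nabla\psi_j|\,dx+\sum_j\int_{\Gamma_j}(\psi_{j+1}-\psi_j)\,d\Hm^1 .
\]
Since $2\Hm^1\res\Gamma_j=|D\chi_{E_j}|+|D\chi_{E_{j+1}}|-|D\chi_{E_{j+2}}|$, the quantity $Q$ is continuous under convergence of the $\chi_{E_j}$ in the BV norm.

Call $u$ \emph{calibrated} if its jump set is a finite planar graph with straight oriented edges, and there is a $1$-Lipschitz function $\Psi$ on the vertices, such that along each edge
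\begin{itemize}
\item $\Psi$ increases by the length of the edge, and
\item the value of $u$ on the left is $\omega$ times its value on the right.
\end{itemize}
In this case we extend $\Psi$ to a $1$-Lipschitz function on $\R^2$; it has slope $1$ along each edge. By Stokes' theorem,
\[
\sum_j\int_{\Gamma_j}(\psi_{j+1}-\psi_j)\,d\Hm^1=-\sum_j\int_{E_j}d\Psi\wedge d\psi_j ,
\]
and therefore $Q(u)\ge0$.

Let $a=\sqrt2+1$ and $b=\sqrt2-1$, so that $a+b=\sqrt2(a-b)$. The diagonals divide $[-a,a]^2\setminus[-b,b]^2$ into four trapezoids. Let $w=\omega$ on the left and right ones, $w=\omega^2$ on the top and bottom ones, and $w=1$ elsewhere. For $\sigma_1,\sigma_2\in\{-1,1\}$ put
\[
\Psi_0(\sigma_1a,\sigma_2a):=\sigma_1\sigma_2a,\qquad\Psi_0(\sigma_1b,\sigma_2b):=-\sigma_1\sigma_2b .
\]
Across the twelve edges, $\Psi_0$ changes by $2a$, $2b$ or $a+b$, which are their lengths. For the other pairs of vertices the difference is $0$, $a-b$ or $a+b$, and is less than the distance. With the edges oriented in the direction of increasing $\Psi_0$, the second condition holds as well. So $w$ is calibrated.

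Let $u$ be calibrated by $\Psi$, and let $x_0$ lie on no line through two vertices. Then
\[
\max_p\,(\Psi(p)-|x_0-p|)<\min_p\,(\Psi(p)+|x_0-p|),
\]
where $p$ runs over the vertices. Choose $c$ strictly between these two numbers. For small $r>0$, the product $u(x)\,w((x-x_0)/r)$ is again calibrated, with the values $c+r\Psi_0((x-x_0)/r)$ at the new vertices.

Starting from $w$, we repeat this step. At the $l$th step we place the new square, of scale $r_l\le r_{l-1}/100$, inside the $l$th set of a countable base of the plane. As $\sum r_l<\infty$, the increments of the characteristic functions are summable in the BV norm. Hence the limit map $u$ has $Q(u)\ge0$ for every $Y$, and so is $1$-harmonic. At step $l$ each of the three values occupies an area of at least $4b^2r_l^2$ in the new square, and the later steps change $u$ on a set of smaller total area. This proves the theorem.
\end{proof}

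\end{document}
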